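\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tabularx}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spar}{\operatorname{sp}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\HT}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ceil}[1]{\lceil#1\rceil}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{A Nonadaptive Sparse Fourier Transform on Every Finite Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

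\begin{abstract}
Let $G$ be any finite group of order at most $N$, given only by generators
and a black box for multiplication and inversion. A signal on $G$ is
\emph{$k$-sparse} if its translates span a space of dimension at most $k$.
For abelian $G$, this means at most $k$ nonzero Fourier coefficients.
We give a randomized algorithm that queries an arbitrary $X\colon G\to\C$
nonadaptively and, with probability at least $9/10$, returns a $k$-sparse
$Y$ with
\[
 \norm{X-Y}_2^2\le(1+\eps)\min_{Y'\ k\text{-sparse}}\norm{X-Y'}_2^2 .
\]
Its cost, in exact operations, is polynomial in $k$, $1/\eps$, $\log N$, and
the number of generators. It needs no tail estimate, no bound on the dynamic
range, and no information about the subgroups or representations of $G$.
The irreducible representations that support $Y$ are constructed from the
queries. In particular, we obtain a Goldreich--Levin theorem for all finite
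groups.

When a suitable subgroup chain is known, a second algorithm needs only about
$(k/\eps^2)\log^2N\log(1/\delta)$ queries, at the price of an additive error
$\delta\norm X_2^2$. This covers all permutation groups and all solvable
groups with an effective composition series.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a finite group and $X\colon G\to\C$ a signal. For each irreducible
unitary representation (\emph{irrep}) $\rho$ of $G$, of dimension $d_\rho$,
the Fourier coefficient of $X$ is a $d_\rho\times d_\rho$ matrix:
\[
 \wh X(\rho)=\E_{g\in G}X(g)\rho(g)^*,\qquad
 X(g)=\sum_\rho d_\rho\tr\bigl(\wh X(\rho)\rho(g)\bigr).
\]
Sums over $\rho$ run over one irrep from each equivalence class. Put
$\norm X_2^2=\E_g|X(g)|^2$, and let $\norm{\wh X}_\infty$ be the largest
operator norm of a coefficient. The \emph{sparsity} of a signal and its
\emph{$k$-sparse tail} are
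\[
 \spar(Y)=\sum_\rho d_\rho\rank\wh Y(\rho),\qquad
 \sigma_k(X)=\min_{\spar(Y)\le k}\norm{X-Y}_2 .
\]
We write $\HT_k(X)$ for a minimizer. On an abelian group these are the usual
notions. In general, $\spar(Y)$ is the dimension of the span of the translates
of $Y$. For example, $Y$ is $k$-sparse if its spectrum lies in blocks with $k$
entries in total, or if it is constant on the cosets of a subgroup of index at
most $k$.

Fast algorithms for the full transform exist on every finite group
\cite{Cla89,Uma19}. A sparse Fourier transform seeks an approximation with
error comparable to $\sigma_k(X)$ in time polynomial in $k$ and $\log|G|$.
The known algorithms work on explicitly presented abelian groups, where a
frequency is a vector of residues that can be found digit by digit.
A general group offers no such coordinates. It may have exponentially many
irreps of small dimension, and we may not know how to write down any of them.
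We show that the signal itself supplies the representations that are needed.

\subsection{Main result and related work}

A \emph{black-box group} \cite{BS84} is given by generators
$s_1,\dots,s_\ell$, a bound $N\ge\max\{|G|,2\}$, and oracles for products and
inverses. An \emph{explicit signal} is a list of inequivalent irreps, each
specified by its matrices at the generators, with a coefficient matrix for
each. Operations are counted in the exact model of Section~\ref{sec:model}.

\begin{theorem}[Sparse Fourier recovery on every finite group]\label{thm:main}
Let $G$ be a black-box group, $k\ge1$, and $0<\eps\le1$. There is a randomized
algorithm that queries any fixed $X\colon G\to\C$ nonadaptively and computes
explicit signals $W$ and $Y=\HT_k(W)$ such that, with probability at least
$9/10$,
\[
 \norm{\wh X-\wh W}_\infty\le\frac{\eps}{\sqrt k}\,\sigma_k(X)
 \qquad\text{and}\qquad
 \norm{X-Y}_2^2\le(1+\eps)\,\sigma_k(X)^2 .
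\]
The numbers of queries and operations are $\poly(k,1/\eps,\ell,\log N)$.
\end{theorem}

The algorithm receives nothing about $X$ besides the query answers.
In particular, it recovers a $k$-sparse signal exactly.

With more information about the group, the query count becomes nearly linear
in $k$. For $b\ge2$, a \emph{$b$-chain} is a sequence of subgroups
$1=K_0<K_1<\dots<K_L=G$ in which every step is of one of two types.
\begin{enumerate}
\item[(i)] The index $[K_j:K_{j-1}]$ is at most $b$, and a left transversal is
given.
\item[(ii)] $K_{j-1}$ is normal in $K_j$ of known prime index $p_j$, of any
size, and an element $g_j\in K_j\setminus K_{j-1}$ is given. The transversal
is $\{g_j^i:0\le i<p_j\}$.
\end{enumerate}
The chain comes with a routine that factors an element of $K_j$ as a
transversal element times an element of $K_{j-1}$, returning the exponent $i$
in case (ii). For a permutation group of degree $n$, the Schreier--Sims
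algorithm provides an $n$-chain and this routine in polynomial time
\cite{Ser03}. A composition series of a solvable group, with computable normal
forms, is a chain of type (ii).

\begin{theorem}[Nearly linear query complexity]\label{thm:chain}
Let $G$ be a group of order $N\ge2$ with a $b$-chain. Let $k\ge1$,
$0<\eps\le1$, and $0<\delta\le1/4$. There is a randomized algorithm that
returns an explicit $k$-sparse $Y$ such that, with probability at least $9/10$,
\[
 \norm{X-Y}_2^2\le(1+\eps)\,\sigma_k(X)^2+\delta\norm X_2^2 .
\]
It uses $\poly(k,b,1/\eps,\log N,\log(1/\delta))$ operations and
\[
 O\!\left(\frac{k}{\eps^2}\,\log^2N\,\log\frac1\delta\,
 \log^5\frac{bk\log N\log(1/\delta)}{\eps}\right)
\]
nonadaptive queries. If all irreps of $G$ are known to have dimension at most
$d_{\max}$, then $\log^2N$ may be replaced by $d_{\max}\log N$.
\end{theorem}

The dependence on $k$ is optimal up to logarithms, since order $k$ queries are
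needed even on an abelian group with known frequencies. The main ingredient of
Theorem~\ref{thm:main} is the following.

\begin{theorem}[Goldreich--Levin theorem for all finite groups]\label{thm:gl}
Let $G$ be a black-box group, $Z\colon G\to\C$ a signal with $|Z|\le1$, and
$0<\theta,\gamma\le1$. With $\poly(1/\theta,1/\gamma,\ell,\log N)$ nonadaptive
queries and operations, one can compute a list that, with probability at least
$1-\gamma$, consists of inequivalent irreps, contains every $\rho$ with
$\norm{\wh Z(\rho)}\ge\theta$, and contains only $\rho$ with
$\norm{\wh Z(\rho)}\ge\theta/2$.
\end{theorem}

Any element may be appended to the generators. Thus the algorithm evaluates
these irreps even at elements for which no word in the generators is known.
On a cyclic group, a signal correlated with a faithful character therefore
yields discrete logarithms, as in the reduction of Blum and Micali
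\cite{BM84}.

Goldreich and Levin \cite{GL89} and Kushilevitz and Mansour \cite{KM93} find
the heavy coefficients of a bounded signal on the Boolean cube. Akavia,
Goldwasser, and Safra \cite{AGS03} do so on explicit abelian groups.
Tail-relative guarantees in time nearly linear in $k$ are known in dimension
one \cite{HIKP12,Kap17}. For $(\Z/n\Z)^d$ with $d$ unrestricted, Nakos, Song,
and Wang \cite{NSW19} use $O(k\log k\log N)$ samples and time nearly linear in
$N$, while \cite{KVZ19,BKM23} achieve sublinear time for exactly sparse or
strongly separated signals.

Our starting point is the work of Cheraghchi and Lyu \cite{CL26}. They obtain
$O(k\log k\log N)$ nonadaptive queries and $\poly(k\log N)$ time on
$(\Z/b^a\Z)^d$ for fixed $b$. Their factor $1+\eps$ requires either a tail
estimate or an additive error, and they leave open groups with large prime
factors.

The closest non-abelian result is due to Boneh \cite{Bon95}, who generalized
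the Kushilevitz--Mansour learning algorithm using group representations.
That approach relies on explicit knowledge of subgroups and representations,
and it does not give a tail-relative guarantee. List decoding of homomorphisms
between groups is a related but different problem, solved for particular
classes and presentations of groups; see \cite{BBW18}. We know of no earlier
analogue of Theorem~\ref{thm:gl} for arbitrary groups, and of no earlier
sublinear-time $\ell_2/\ell_2$ algorithm for arbitrary signals on
non-abelian groups. Table~\ref{tab:comparison} summarizes the comparison.

\begin{table}[t]
\centering\small
\caption{Selected results at constant accuracy. All are sublinear in time
except \cite{NSW19}.}\label{tab:comparison}
\begin{tabularx}{\textwidth}{|l|X|l|X|}
\hline
Source & Groups & Queries & Guarantee\\ \hline
\cite{AGS03} & explicit abelian & polynomial & heavy coefficients of bounded
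signals\\ \hline
\cite{Bon95} & known subgroups and representations & polynomial & learning
Boolean functions\\ \hline
\cite{NSW19} & $(\Z/n\Z)^d$ & $O(k\log k\log N)$ & $\ell_\infty/\ell_2$, given
tail and range bounds\\ \hline
\cite{CL26} & $(\Z/b^a\Z)^d$, $b$ fixed & $O(k\log k\log N)$ &
$\ell_2/\ell_2$; $\ell_\infty/\ell_2$ given a tail estimate\\ \hline
Theorem~\ref{thm:main} & all, as black boxes & polynomial & $\ell_2/\ell_2$ and
$\ell_\infty/\ell_2$, no side information\\ \hline
Theorem~\ref{thm:chain} & permutation, solvable & $k\log^{O(1)}N$ &
$\ell_2/\ell_2$ with additive error $\delta=1/\poly(N)$\\ \hline
\end{tabularx}
\end{table}

\paragraph{Limitations and open questions.}
The polynomial in Theorem~\ref{thm:main} has large degree. We do not know
whether nearly linear query complexity and polynomial time can be achieved
together in black-box groups. On the groups treated in \cite{CL26}, our query
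bound has more logarithmic factors than theirs. Neither of our algorithms runs
in time nearly linear in $k$; to our knowledge, that goal remains open even on
$(\Z/2^a\Z)^d$. Our model is exact and includes spectral decomposition as a
primitive. We prove no bound on bit complexity.

\subsection{Overview of techniques and sketch of the results}

\paragraph{An approximate representation.}
The covariance operator of the translates of $Z$ commutes with translation.
Its top eigenspace therefore carries a representation $\pi$ of $G$, composed
of the heavy irreps. Gowers and Hatami \cite{GH17} use spectral truncation in
a similar way to prove the existence of representations. By sampling
translates, in the manner of Frieze, Kannan, and Vempala \cite{FKV04}, we
approximate $\pi(x)$ at any chosen $x$, in one common basis.

This accuracy is only inverse polynomial, and it does not identify $\pi$.
Distinct characters of a cyclic group of order $N$ can differ by $O(1/N)$ at
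the generator. Moreover, the basis is known only approximately, so there is no
canonical matrix to which we could round.

\paragraph{Rounding the character.}
We round a quantity that does not depend on the basis. The eigenvalues of
$\pi(x)$ are roots of unity of order at most $N$. Rough approximations to
$\pi(x),\pi(x^2),\pi(x^4),\dots$ determine them exactly, with multiplicities.
This step adapts phase estimation \cite{Kit95} and rational reconstruction
\cite{Sho97}. It turns noisy access to $Z$ into \emph{noiseless} access to the
character of $\pi$. Character values are inner products of the matrices
$\pi(x)$, so linear algebra then gives an exact representation, much as one
realizes an automaton from its Hankel matrix \cite{BBB00}.

Exact irreps allow exact subtraction. We alternate between locating irreps and
refitting by least squares, as in \cite{CL26}. Clipping the residual at an
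empirical quantile removes the need to know its norm, and a counting argument
shows that $k+1$ rounds suffice regardless of dynamic range.

\paragraph{Searching a chain with few queries.}
For Theorem~\ref{thm:chain}, we follow irreps up the subgroup chain, as in
\cite{KM93,Bon95}, and share samples across resolutions, as in \cite{CL26}.
The test of \cite{CL26} uses the average magnitude of a projection of the
signal. This statistic no longer suffices: a heavy irrep can split into many
constituents on a subgroup, each with small average magnitude. We use instead
the \emph{fraction} of the energy on a random coset that a constituent
captures. Lemma~\ref{lem:energy} shows that constituents with a small fraction
contribute little to any coefficient, however many of them there are.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the model and collects tools.
Sections~\ref{sec:approx} and~\ref{sec:exact} prove Theorem~\ref{thm:gl}.
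Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and
Section~\ref{sec:chain} proves Theorem~\ref{thm:chain}.
Section~\ref{sec:matrices} gives an application to low-rank approximation.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $e(x)=\exp(2\pi\mathrm ix)$, and $\log$ has base two. For a matrix,
$\norm A$ is the operator norm and $\norm A_F$ the Frobenius norm. For signals,
$\langle X,Y\rangle=\E_g\overline{X(g)}Y(g)$ and $\norm X_1=\E_g|X(g)|$.
All representations are unitary. For an integer $n\ge0$, put
\[
 \kappa_n(x)=2^{-n}\sum_{0\le i<2^n}e(ix),\qquad\text{so that}\qquad
 |\kappa_n(x)|=\frac{|\sin(\pi2^nx)|}{2^n|\sin\pi x|}.
\]
For $|x|\le1/2$, this formula gives
\begin{equation}\label{eq:kernel}
 |\kappa_n(x)|\ge\tfrac9{10}\ \text{ if }2^n|x|\le\tfrac14,\qquad
 |\kappa_n(x)|\ge\tfrac2\pi\ \text{ if }2^n|x|\le\tfrac12,\qquad
 |\kappa_n(x)|\le\tfrac14\ \text{ if }2^n|x|\ge2 .
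\end{equation}

\subsection{Fourier analysis on $G$}

Parseval's identity states
$\langle X,Y\rangle=\sum_\rho d_\rho\tr(\wh X(\rho)^*\wh Y(\rho))$.
We use repeatedly that
\begin{equation}\label{eq:basic}
 \norm{\wh X}_\infty\le\norm X_1\le\norm X_2,\qquad
 \sum_{\rho:\,\norm{\wh X(\rho)}\ge\theta}d_\rho\le\frac{\norm X_2^2}{\theta^2}.
\end{equation}
Let $r$ be the right regular representation, $(r(g)F)(a)=F(ag)$. For a signal
$Z$, write $Z_y=r(y)Z$ and define the operator
$S_ZF=\E_y\langle Z_y,F\rangle Z_y$ on $L^2(G)$.

\begin{lemma}[Covariance of translates]\label{lem:cov}
The eigenvalues of $S_Z$ are the squared singular values of the matrices
$\wh Z(\rho)$, each repeated $d_\rho$ times. For $t>0$, the span of the
eigenvectors with eigenvalue at least $t$ is invariant under $r$. It contains
$\rho$ if and only if $\norm{\wh Z(\rho)}^2\ge t$.
\end{lemma}

\begin{proof}
A change of variables gives $\wh{r(g)F}(\rho)=\rho(g)\wh F(\rho)$. Hence
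$\langle Z_y,F\rangle=\sum_\psi d_\psi\tr(\psi(y)^*\wh F(\psi)\wh Z(\psi)^*)$.
By Schur orthogonality,
\[
 \wh{S_ZF}(\rho)=\E_y\langle Z_y,F\rangle\,\rho(y)\wh Z(\rho)
 =\wh F(\rho)\,\wh Z(\rho)^*\wh Z(\rho).
\]
Thus $r$ acts on each block by left multiplication and $S_Z$ by right
multiplication. Each eigenvector of $\wh Z(\rho)^*\wh Z(\rho)$ contributes one
copy of $\rho$ to the corresponding eigenspace.
\end{proof}

The range of $S_Z$ is the span of the translates of $Z$, so this span has
dimension $\spar(Z)$.

By the Eckart--Young theorem, $\HT_k(W)$ is obtained by truncating the singular
value decomposition of each $\wh W(\rho)$ at some rank $r_\rho$, with
$\sum_\rho d_\rho r_\rho\le k$. For explicit $W$, the best ranks are found in
polynomial time by the knapsack dynamic program. The next lemma is a version of
the usual analysis of singular value projection \cite{JMD10}.

\begin{lemma}[Hard-thresholding stability]\label{lem:ht}
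For all signals $X$ and $W$,
\[
 \norm{X-\HT_k(W)}_2\le\sigma_k(X)+2\sqrt{2k}\,\norm{\wh W-\wh X}_\infty .
\]
\end{lemma}

\begin{proof}
Put $Y=\HT_k(W)$, $Y'=\HT_k(X)$, $\sigma=\sigma_k(X)$, and
$\Delta=\norm{\wh W-\wh X}_\infty$. Expanding
$\norm{W-Y}_2^2\le\norm{W-Y'}_2^2$ gives
\[
 \norm{X-Y}_2^2-\sigma^2\le2\,\mathrm{Re}\langle W-X,Y-Y'\rangle .
\]
Since $\spar(Y-Y')\le2k$, Cauchy--Schwarz bounds the weighted sum of the trace
norms of the coefficients of $Y-Y'$ by $\sqrt{2k}\norm{Y-Y'}_2$. The right side
is therefore at most $2\Delta\sqrt{2k}\,(\norm{X-Y}_2+\sigma)$. Divide by the
last factor; if it is zero, there is nothing to prove.
\end{proof}

\subsection{Computational model}\label{sec:model}

A query, a group operation, a call to the factoring routine of a chain, and a
uniform draw from a range of integers each cost one operation. So do exact
complex arithmetic, real comparisons, and square roots. We allow two further
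primitives at polynomial cost: evaluating $e(x)$ for a rational $x$ given in
binary, and computing the spectral decomposition of a Hermitian matrix.
There is no floor operation on real numbers.

Every algorithm aborts if a step is undefined, or if a list or matrix exceeds
the size proved for a successful run. The cost bounds thus hold on all
executions.

In a black-box group, each element we construct is stored with a straight-line
program in the generators. A stored representation can then be evaluated at
that element. Random elements come from the following theorem.

\begin{proposition}[Babai \cite{Bab91}]\label{prop:babai}
For every $\zeta>0$, a randomized straight-line program in the generators, of
length $\poly(\ell,\log N,\log(1/\zeta))$ and constructible in that time,
produces an element within total variation distance $\zeta$ of uniform.
\end{proposition}

We analyze our algorithms with exactly uniform elements. An algorithm that
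needs $m$ of them is implemented by independent runs of
Proposition~\ref{prop:babai} with $\zeta=\gamma/m$. This adds at most $\gamma$
to its failure probability, because the value of a representation depends only
on the element and not on the program for it.

In a group with a chain, the generators are the given transversals and the
elements $g_j$. A product of uniform transversal elements is uniform in $K_j$.
Representations are evaluated by factoring and repeated squaring.

\begin{lemma}[Decomposition; cf.\ \cite{Dix70,BF91}]\label{lem:split}
Given the matrices of a representation at a generating set, one can compute
its irreducible constituents in polynomial time. One can also test whether two
irreps are equivalent, and if so find a unitary intertwiner.
\end{lemma}

\begin{proof}
Solve the linear equations for the commutant. If it consists of scalars, the
representation is irreducible. Otherwise it contains a nonscalar Hermitian
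matrix, whose eigenspaces are proper invariant subspaces; recurse on them.
Intertwiners also solve linear equations. By Schur's lemma, a nonzero
intertwiner of irreps is a multiple of a unitary one.
\end{proof}

\subsection{Probability tools}

For a binomial variable $\xi$ with mean $\mu$, we use the bounds
$\Pr[\xi\le\mu/2]\le\exp(-\mu/8)$ and $\Pr[\xi\ge h]\le(\mathrm e\mu/h)^h$ for
$h\ge\mu$. We also use the following case of the matrix Bernstein inequality.

\begin{proposition}[{\cite[Theorem~1.6]{Tro12}}]\label{prop:bernstein}
Let $A=\zeta U$ be a random $d\times d$ matrix, where $U$ is unitary and the
scalar $\zeta$ satisfies $|\zeta|\le\lambda$ and $\E|\zeta|^2\le\nu$. With
probability at least $1-2d\exp(-h)$, the mean of $m$ independent copies of $A$
is within $2\sqrt{\nu h/m}+2\lambda h/m$ of $\E A$ in operator norm.
\end{proposition}

The norm of an arbitrary signal cannot be estimated from few queries.
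The next lemma provides a substitute.

\begin{lemma}[Clipping]\label{lem:clip}
Let $R$ be a signal and $0<\tau,\gamma\le1$. From
$O(\tau^{-2}\log(2/\gamma))$ uniform queries one can compute $\lambda\ge0$ such
that, with probability at least $1-\gamma$, the signal
$R'=R\cdot\mathbf 1[|R|\le\lambda]$ satisfies
\[
 \norm{R-R'}_1\le\tfrac\tau4\norm R_2,\qquad \lambda\le\tfrac{16}\tau\norm R_2 .
\]
\end{lemma}

\begin{proof}
Put $p=\tau^2/16$ and $h=\ceil{4\ln(2/\gamma)}$. Take $\ceil{2h/p}$ samples,
and let $\lambda$ be the $h$th largest sampled value of $|R|$.

Let $\lambda_0\ge0$ be least with $\Pr[|R|>\lambda_0]\le p$. Then
$\Pr[|R|\ge\lambda_0]\ge p$, so at least $2h$ samples are expected to reach
$\lambda_0$. Hence $\lambda\ge\lambda_0$ except with probability $\exp(-h/4)$,
and Cauchy--Schwarz then gives the first bound.

By Markov's inequality, $\Pr[|R|>16\norm R_2/\tau]\le p/16$. The expected
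number of such samples is at most $3h/16$. There are fewer than $h$ of them
except with probability $(3\mathrm e/16)^h\le\exp(-h/4)$, which gives the
second bound.
\end{proof}

For a list $\Lambda$ of inequivalent irreps, let $V_\Lambda$ be the span of
their matrix entries, and let $P_\Lambda$ be the orthogonal projection onto it.

\begin{lemma}[Least squares]\label{lem:ls}
Suppose $\dim V_\Lambda\le D$ and $0<\tau,\gamma\le1$. Take
$m\ge8D^2/(\gamma\tau^2)$ uniform points. With probability at least $1-\gamma$,
no nonzero member of $V_\Lambda$ vanishes at all these points, and the
least-squares fit $F\in V_\Lambda$ to $X$ on them satisfies
$\norm{F-P_\Lambda X}_2\le\tau\norm{X-P_\Lambda X}_2$.
\end{lemma}

\begin{proof}
The functions $\sqrt{d_\rho}\,\rho_{ij}$ form an orthonormal basis of
$V_\Lambda$. The vector $f(g)$ of their conjugated values has squared length
$\dim V_\Lambda$ at every $g$. Let $\Gamma$ be the sample mean of $f(g)f(g)^*$,
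and let $u$ be the sample mean of $(X-P_\Lambda X)(g)f(g)$. Then $\E\Gamma=I$,
$\E u=0$, and
\[
 \E\norm{\Gamma-I}_F^2\le D^2/m,\qquad
 \E\norm u^2\le D\norm{X-P_\Lambda X}_2^2/m .
\]
By Markov's inequality, with probability at least $1-\gamma$ we have
$\norm{\Gamma-I}\le1/2$ and $\norm u\le\tau\norm{X-P_\Lambda X}_2/2$.
Then $\Gamma$ is invertible, which is the first assertion. The coordinate
vector of $F-P_\Lambda X$ is $\Gamma^{-1}u$, which gives the second.
\end{proof}

\section{An approximate representation from sampled translates}
\label{sec:approx}

In this section we approximate one representation of $G$ at a prescribed list
of elements. The representation depends on the samples, but it is the same for
all elements of the list.

\begin{proposition}\label{prop:approx}
Let $|Z|\le1$, let $0<\theta,\eta,\gamma\le1$, and let $\mathcal X$ be a list
of elements of $G$. With $\poly(|\mathcal X|,1/\theta,1/\eta,1/\gamma)$ uniform
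elements, nonadaptive queries, and operations, one can compute matrices $A_x$
for $x\in\mathcal X$. With probability at least $1-\gamma$, there is a
representation $\pi$ of $G$, of dimension at most $2/\theta^2$, such that:
\begin{enumerate}
\item every irrep with $\norm{\wh Z(\rho)}\ge\theta$ occurs in $\pi$, and every
irrep that occurs has $\norm{\wh Z(\rho)}\ge\theta/2$;
\item $\norm{A_x-\pi(x)}\le\eta$ for all $x\in\mathcal X$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Sampling.}
Set $\xi=\eta\theta^5/800$, $m=\ceil{2/(\gamma\xi^2)}$, and
$m'=(|\mathcal X|+1)m$. Draw uniform elements $y_1,\dots,y_m$ and
$a_1,\dots,a_{m'}$. For $x\in\mathcal X\cup\{1\}$, compute the $m\times m$
matrix
\[
 \wt\Gamma_x(i,j)=\frac1{mm'}\sum_{u=1}^{m'}\overline{Z(a_uy_i)}\,Z(a_uxy_j).
\]
For the analysis, let $\Psi\colon\C^m\to L^2(G)$ have columns
$Z_{y_j}/\sqrt m$, so $\norm\Psi\le1$. Put $S=S_Z$ and
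$\Gamma_x=\Psi^*r(x)\Psi$.

The operator $\Psi\Psi^*$ is a mean of $m$ independent operators with
expectation $S$ and Frobenius norm at most one. Hence
$\E\norm{\Psi\Psi^*-S}_F^2\le1/m$. Given the $y_j$, each entry of $\wt\Gamma_x$
has expectation $\Gamma_x(i,j)$ and variance at most $1/(m^2m')$. Hence
$\E\norm{\wt\Gamma_x-\Gamma_x}_F^2\le1/m'$. By Markov's inequality, with
probability at least $1-\gamma$,
\begin{equation}\label{eq:good}
 \norm{\Psi\Psi^*-S}\le\xi,\qquad
 \norm{\wt\Gamma_x-\Gamma_x}\le\xi\quad(x\in\mathcal X\cup\{1\}).
\end{equation}
Assume \eqref{eq:good} from now on.

\emph{A spectral gap.}
The matrix $\wt\Gamma_1$ is positive semidefinite with trace at most one, so
at most $2/\theta^2$ of its eigenvalues reach $\theta^2/2$. We can therefore
choose $t\in[\theta^2/2,\theta^2]$ at distance at least $\Delta=\theta^4/20$
from all its eigenvalues. Let $\Sigma$ be the diagonal matrix of the $D$
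eigenvalues above $t$. Let $C$ be the $m\times D$ matrix of corresponding
orthogonal eigenvectors, scaled so that
\[
 \wt\Gamma_1C=C\Sigma,\qquad C^*\wt\Gamma_1C=I .
\]
Then $\norm C^2\le2/\theta^2$. The algorithm outputs $A_x=C^*\wt\Gamma_xC$.

The matrices $\Gamma_1=\Psi^*\Psi$ and $\Psi\Psi^*$ have the same nonzero
eigenvalues. By \eqref{eq:good} and Weyl's inequality, the sorted eigenvalues
of $\wt\Gamma_1$ and $S$, padded with zeros, differ by at most $2\xi<\Delta$.
So $S$ has exactly $D$ eigenvalues that are at least $t$. Let $V$ be the span
of their eigenvectors, and let $P$ be the projection onto $V$.
By Lemma~\ref{lem:cov}, $V$ is invariant and its constituents are as required
in item~1. If $D=0$ we are done.

\emph{A common basis.}
Put $T=\Psi C$ and $\beta=\eta/10=80\xi/\theta^5$. Then
$\norm{T^*T-I}\le2\xi/\theta^2\le\beta$. Moreover,
\[
 E:=ST-T\Sigma=(S-\Psi\Psi^*)\Psi C+\Psi(\Gamma_1-\wt\Gamma_1)C
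\]
has norm at most $4\xi/\theta$. The component $T_\perp=(I-P)T$ satisfies
$T_\perp=(ST_\perp-(I-P)E)\Sigma^{-1}$. Since $S$ has norm at most $t$ on
$V^\perp$, we get
\[
 \norm{T_\perp}\le\frac{t\norm{T_\perp}+\norm E}{t+\Delta},
 \qquad\text{and hence}\qquad
 \norm{T_\perp}\le\frac{\norm E}\Delta\le\beta .
\]
Thus $(PT)^*(PT)=T^*T-T_\perp^*T_\perp$ is within $2\beta$ of $I$. The polar
factor $T_0$ of $PT$ is an isometry from $\C^D$ into $V$ with
$\norm{T-T_0}\le3\beta$. It is onto because $\dim V=D$.

Consequently $\pi(x)=T_0^*r(x)T_0$ is a representation, equivalent to the one
on $V$. Since $C^*\Gamma_xC=T^*r(x)T$,
\[
 \norm{A_x-\pi(x)}\le\frac{2\xi}{\theta^2}+3\beta(2+3\beta)\le8\beta\le\eta .
 \qedhere
\]
\end{proof}

\section{From approximate matrices to exact representations}\label{sec:exact}

\subsection{Exact eigenvalues from approximate powers}

\begin{lemma}\label{lem:phase}
Let $U$ be a $D\times D$ unitary matrix of order at most $N$, and put
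$n=\ceil{\log(16N^2)}$. Suppose we are given matrices $A_j$ with
$\norm{A_j-U^{2^j}}\le1/(10n)$ for $0\le j<n$. In $\poly(D,\log N)$ operations,
one can compute the rational numbers $\varphi\in[0,1)$ for which $e(\varphi)$
is an eigenvalue of $U$, together with their multiplicities.
\end{lemma}

\begin{proof}
Call these numbers the \emph{phases}, and measure distances modulo one.
For $0\le i\le n$, let
\[
 \Pi_i(x)=\prod_{j<i}\frac{I+e(-2^jx)U^{2^j}}2
 =2^{-i}\sum_{0\le u<2^i}e(-ux)U^u .
\]
Its singular values are $|\kappa_i(\varphi-x)|$, as $\varphi$ runs over the
phases with multiplicity. Let $\wt\Pi_i(x)$ be the same product with $A_j$ in
place of $U^{2^j}$. The exact factors are contractions, so
\[
 \norm{\wt\Pi_i(x)-\Pi_i(x)}\le\Bigl(1+\frac1{20n}\Bigr)^n-1<\frac1{10}.
\]

At level $i$ we retain a subset of the grid $2^{-i-1}\Z/\Z$. At level zero we
retain both points. At level $i\ge1$, the candidates are $x$ and
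$x\pm2^{-i-1}$ for each $x$ retained at level $i-1$. A candidate $x$ is
retained if $\norm{\wt\Pi_i(x)}\ge1/2$.

We claim that every grid point $x$ within $2^{-i-2}$ of a phase is retained.
Some point of the preceding grid lies within $2^{-i-1}$ of that phase, and it
was retained by induction. Its distance from $x$ is a multiple of $2^{-i-1}$
and is less than $2^{-i}$. So $x$ is a candidate, and it passes by
\eqref{eq:kernel}. Conversely, \eqref{eq:kernel} shows that every retained
point is within $2^{1-i}$ of a phase. At most $9D$ points are therefore
retained at any level.

At level $n$, each retained point is within $1/(8N^2)$ of a phase, and each
phase has a retained point this close. Phases are fractions with denominator
at most $N$, and distinct such fractions are at least $1/N^2$ apart.
Continued fractions therefore recover all the phases.

Finally, distinct phases are at least $1/N\ge2^{1-n}$ apart. For a phase
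$\varphi$, the singular value one of $\Pi_n(\varphi)$ has the multiplicity of
$\varphi$, and all others are at most $1/4$. This multiplicity is the number of
singular values of $\wt\Pi_n(\varphi)$ above $1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gl}}

\begin{proof}
Let $\Lambda_0=\{\rho:\norm{\wh Z(\rho)}\ge\theta/2\}$. By \eqref{eq:basic},
$\dim V_{\Lambda_0}\le16/\theta^4$. Draw $q=\poly(1/\theta,1/\gamma)$ uniform
elements $c_1,\dots,c_q$. By Lemma~\ref{lem:ls}, except with probability
$\gamma/3$, no nonzero member of $V_{\Lambda_0}$ vanishes at all of them.

\emph{The character.}
Put $n=\ceil{\log(16N^2)}$. Apply Proposition~\ref{prop:approx}, with
$\eta=1/(10n)$ and failure probability $\gamma/3$, to the elements
\[
 (c_u^{-1}s\,c_v)^{2^j},\qquad
 1\le u,v\le q,\quad s\in\{1,s_1,\dots,s_\ell\},\quad 0\le j<n .
\]
These are formed by repeated squaring before any query. Let $\pi$ be the
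resulting representation; if it has dimension zero, return the empty list.
Lemma~\ref{lem:phase} gives the eigenvalues of each $\pi(c_u^{-1}sc_v)$, and
hence the exact values
\[
 H_s(u,v)=\tr\pi(c_u^{-1}sc_v)=\tr\bigl(\pi(c_u)^*\,\pi(s)\pi(c_v)\bigr).
\]

\emph{The representation.}
Let $\mathcal A$ be the linear span of $\pi(G)$, with the Frobenius inner
product. The matrices $\pi(c_u)$ span $\mathcal A$. Indeed, if a linear
functional $f$ vanishes on them, then $g\mapsto f(\pi(g))$ is a member of
$V_{\Lambda_0}$ that vanishes at every $c_u$. It is therefore zero.

Left multiplication, $M(g)A=\pi(g)A$, is a unitary representation on
$\mathcal A$. It has the same set of constituents as $\pi$. In one direction,
$\mathcal A$ is an invariant subspace of the full matrix space, which is a sum
of copies of $\pi$. In the other, $A\mapsto Aw$ maps $\mathcal A$ equivariantly
onto the subrepresentation generated by any vector $w$.

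Let $\Phi\colon\C^q\to\mathcal A$ send the $u$th basis vector to $\pi(c_u)$.
Then $\Phi$ is onto, and $H_s=\Phi^*M(s)\Phi$. From the spectral decomposition
of $H_1=\Phi^*\Phi$, compute a matrix $C$ with $\rank H_1$ columns and
$C^*H_1C=I$. Then $\Phi C$ is an isometry onto $\mathcal A$. The computable
matrices $C^*H_{s_i}C$ thus represent $M(s_i)$ in an orthonormal basis.
Lemma~\ref{lem:split} extracts the constituents and removes duplicates.

By item~1 of Proposition~\ref{prop:approx}, this is the required list.
The remaining failure probability $\gamma/3$ pays for the use of
Proposition~\ref{prop:babai}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Set $\tau=\eps/(16\sqrt k)$, $\theta=\tau^2/32$, and $\gamma=1/(100k)$.
The algorithm starts with $\Lambda=\varnothing$ and performs $k+1$ rounds of
the following steps, each on independent samples.
\begin{enumerate}
\item Fit $F\in V_\Lambda$ to $X$ by Lemma~\ref{lem:ls} with accuracy $\tau$,
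and put $R=X-F$.
\item Apply Lemma~\ref{lem:clip} to $R$, obtaining $\lambda$ and $R'$.
\item If $\lambda>0$, apply Theorem~\ref{thm:gl} to $Z=R'/\lambda$ with
threshold $\theta$. Add to $\Lambda$ the returned irreps not already present
up to equivalence.
\end{enumerate}
It then computes one more fit $W\in V_\Lambda$, with accuracy $\tau$, and
returns $W$ and $Y=\HT_k(W)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Resources.}
By \eqref{eq:basic}, each round adds irreps of total dimension at most
$4/\theta^2$. So we may use the fixed bound $D=(4(k+1)/\theta^2)^2$ in every
call to Lemma~\ref{lem:ls}. All sample sizes and locations are then independent
of the answers, and all queries can be made first. A value of $R$ is obtained
from a stored value of $X$ by evaluating the irreps in $\Lambda$ along a
straight-line program. The total cost is polynomial.

There are at most $3k+4$ subroutine calls. Conditional on the success of the
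earlier calls, each fails with probability at most $\gamma$. Allowing $1/100$
for the remaining random elements, all calls succeed with probability more
than $9/10$. Assume that they do.

\emph{One round.}
Suppose $\norm{\wh R(\rho)}>\tau\norm R_2$. By \eqref{eq:basic} and
Lemma~\ref{lem:clip}, $\norm{\wh{R'}(\rho)}>\frac34\tau\norm R_2$. Hence
$\lambda>0$ and $\norm{\wh Z(\rho)}\ge3\tau^2/64\ge\theta$, so $\rho$ is
returned. Since $\wh F$ vanishes outside $\Lambda$, every irrep that is still
outside $\Lambda$ after the round satisfies
\begin{equation}\label{eq:missing}
 \norm{\wh X(\rho)}=\norm{\wh R(\rho)}\le\tau\norm R_2 .
\end{equation}

\emph{A round with small residual.}
Write $\sigma=\sigma_k(X)$, and let $r_\rho$ be the ranks of the coefficients
of $\HT_k(X)$. At most $k$ irreps have $r_\rho>0$. Therefore some round adds
none of them to $\Lambda$. Consider this round, and let
$a=\norm{X-P_\Lambda X}_2$ at its start. By Lemma~\ref{lem:ls},
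$\norm R_2^2\le2a^2$. Every $\rho\notin\Lambda$ with $r_\rho>0$ satisfies
\eqref{eq:missing}, so
\[
 a^2=\sum_{\rho\notin\Lambda}d_\rho\norm{\wh X(\rho)}_F^2
 \le\sigma^2+\sum_{\rho\notin\Lambda}d_\rho r_\rho\norm{\wh X(\rho)}^2
 \le\sigma^2+2k\tau^2a^2 .
\]
Since $2k\tau^2\le1/2$, we get $a^2\le2\sigma^2$ and $\norm R_2\le2\sigma$.

\emph{The output.}
The list $\Lambda$ only grows. By \eqref{eq:missing} for the round just
considered, every irrep outside the final list has
$\norm{\wh X(\rho)}\le2\tau\sigma$. For the final list we also have
$\norm{W-P_\Lambda X}_2\le\tau a\le2\tau\sigma$. Together with
\eqref{eq:basic}, these bounds give
\[
 \norm{\wh W-\wh X}_\infty\le2\tau\sigma=\frac{\eps\sigma}{8\sqrt k}.
\]
Lemma~\ref{lem:ht} now yields $\norm{X-Y}_2\le(1+\sqrt2\,\eps/4)\sigma$.
The square of this factor is at most $1+\eps$.
\end{proof}

\section{Nearly linear query complexity along a subgroup chain}
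\label{sec:chain}

Throughout this section, $G$ has order $N$ and a $b$-chain. Put
$\mathcal L=\min\{2\log N,d_{\max}\}$, with $d_{\max}=\infty$ if no bound is
supplied. We first fix a signal $Z$ and a threshold $0<\theta\le1$, and search
for the irreps with $\norm{\wh Z(\rho)}>\theta\norm Z_2$. By Parseval's
identity, they have $d_\rho<\theta^{-2}$.

\subsection{The search stages and the normalized energy}

Put $b'=\max\{b,\theta^{-2}\}$. Call step $j$ of the chain \emph{short} if its
index is at most $b'$, and \emph{long} otherwise.

A long step is of type (ii), with prime index $p>\theta^{-2}$; write $g=g_j$.
By Clifford theory, an irrep of $K_j$ of dimension less than $p$ remains
irreducible on $K_{j-1}$ \cite[Corollary~6.19]{Isa76}. For each irrep $\psi$ of
$K_{j-1}$ that extends to $K_j$, fix one extension $\wt\psi$. By Schur's lemma,
the extensions of $\psi$ are the $p$ inequivalent irreps
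\[
 \wt\psi_\varphi(g^iy)=e(i\varphi)\,\wt\psi(g^iy)\quad(y\in K_{j-1}),\qquad
 \varphi\in\{0,1/p,\dots,(p-1)/p\}.
\]

The search has \emph{stages}. A stage has a distribution of \emph{offsets} $z$
and a set of \emph{nodes} $v$. Each node assigns to each offset a unitary
matrix $U_v(z)$ of dimension $d_v$.
\begin{itemize}
\item A short step has one stage. Offsets are uniform in $K_j$. The nodes are
the irreps $\chi$ of $K_j$, with $U_\chi(z)=\chi(z)$. The node of $\chi$ is
$\chi$ itself.
\item A long step has stages $n=1,\dots,\ceil{\log p}$. An offset is a uniform
pair $(i,y)$ with $0\le i<2^n$ and $y\in K_{j-1}$, and it acts as the element
$z=g^iy$. A node is a pair $(\psi,A)$, where $\psi$ extends to $K_j$ and $A$ is
one of the intervals $[u2^{-n},(u+1)2^{-n})\subseteq[0,1)$. If $\varphi_A$ is
the midpoint of $A$, then $U_v(z)=e(i\varphi_A)\wt\psi(g^iy)$. The node of
$\wt\psi_\varphi$ is the pair $(\psi,A)$ with $\varphi\in A$.
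\end{itemize}
There are at most $2\log N$ stages. If $v$ is the node of $\chi$, then
\begin{equation}\label{eq:twist}
 U_v(z)=c(z)\chi(z),\qquad |c(z)|=1,\qquad |\E_zc(z)|\ge2/\pi .
\end{equation}
Indeed, $c=1$ in a short step. In a long step,
$\E_zc(z)=\kappa_n(\varphi_A-\varphi)$ and \eqref{eq:kernel} applies.

For an \emph{anchor} $t\in G$, define
\[
 B_v(t)=\E_zZ(tz)U_v(z)^*,\qquad \nu(t)=\E_z|Z(tz)|^2,\qquad
 x_v(t)=\frac{\norm{B_v(t)}^2}{\nu(t)},\qquad a_v=\E_tx_v(t),
\]
with $0/0=0$. Note that $0\le x_v\le1$ and $\E_t\nu(t)=\norm Z_2^2$.
We call $a_v$ the \emph{normalized energy} of $v$.

\begin{lemma}[Few large nodes, and a surviving path]\label{lem:energy}
Put $\alpha=\theta^2/(3\mathcal L)$.
\begin{enumerate}
\item At every stage, $\sum_vd_va_v\le1$.
\item If $\norm{\wh Z(\rho)}>\theta\norm Z_2$, there are irreps $\chi_j$ of
$K_j$, with $\chi_L=\rho$, such that $\chi_{j-1}$ occurs in the restriction of
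$\chi_j$, and the node of $\chi_j$ has $a_v>\alpha$ at every stage of step $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item~1, it suffices to show $\sum_vd_v\norm{B_v(t)}_F^2\le\nu(t)$.
In a short step this is Parseval's identity on $K_j$. In a long step, put
$F_\psi(i)=\E_yZ(tg^iy)\wt\psi(g^iy)^*$. The $2^n$ functions
$i\mapsto e(i\varphi_A)$ form an orthonormal basis, so
$\sum_A\norm{B_{(\psi,A)}(t)}_F^2=\E_i\norm{F_\psi(i)}_F^2$. Parseval's
identity on $K_{j-1}$ gives
$\sum_\psi d_\psi\norm{F_\psi(i)}_F^2\le\E_y|Z(tg^iy)|^2$. Average over $i$.

\emph{Small nodes at one stage.}
For item~2, fix a stage of step $j$. Every constituent $\chi$ of $\rho|_{K_j}$
has dimension less than $\theta^{-2}$, so it has a node $v=v(\chi)$. Let
$P_\chi$ project onto its isotypic component in the space of $\rho$. With $c$
as in \eqref{eq:twist}, put
\[
 B^\chi(t)=\E_zZ(tz)\,\overline{c(z)}\,\rho(z)^*P_\chi .
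\]
This operator vanishes off the isotypic component. On that component it is a
direct sum of copies of $B_v(t)$. Since $P_\chi$ commutes with $\rho(z)$, and
$tz$ is uniform for every fixed $z$,
\[
 \E_tB^\chi(t)\rho(t)^*=\overline{\E_zc(z)}\;P_\chi\wh Z(\rho).
\]
For unit vectors $u$ and $w$, Cauchy--Schwarz in $t$ gives
\begin{align*}
 |u^*P_\chi\wh Z(\rho)w|
 &\le\frac\pi2\norm{P_\chi u}\;
   \E_t\bigl[\norm{B_v(t)}\,\norm{P_\chi\rho(t)^*w}\bigr]\\
 &\le\frac\pi2\norm{P_\chi u}\sqrt{a_v}\,
   \Bigl(\E_t\,\nu(t)\norm{P_\chi\rho(t)^*w}^2\Bigr)^{1/2}.
\end{align*}
Let $Q$ be the sum of the $P_\chi$ with $a_{v(\chi)}>\alpha$. Sum the last
bound over the other $\chi$, and apply Cauchy--Schwarz in $\chi$. Since
$\sum_\chi\norm{P_\chi u}^2=\sum_\chi\norm{P_\chi\rho(t)^*w}^2=1$, we obtain
\begin{equation}\label{eq:small}
 \norm{(I-Q)\wh Z(\rho)}\le\frac\pi2\sqrt\alpha\,\norm Z_2 .
\end{equation}

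\emph{All stages together.}
An isotypic projection for $K_j$ is a linear combination of $\rho(K_j)$ and
commutes with $\rho(K_j)$. The subgroups are nested, so all these projections
commute. Let $Q_1,\dots,Q_m$ be the projections $Q$ for the successive stages.
Then
\[
 I-Q_1\cdots Q_m=\sum_{s=1}^mQ_1\cdots Q_{s-1}(I-Q_s)
\]
is a sum of mutually orthogonal projections. At most
$\min\{m,d_\rho\}\le\mathcal L$ of them are nonzero. By \eqref{eq:small},
\[
 \norm{(I-Q_1\cdots Q_m)\wh Z(\rho)}^2
 \le\mathcal L\,\frac{\pi^2}4\,\alpha\norm Z_2^2
 \le\theta^2\norm Z_2^2<\norm{\wh Z(\rho)}^2 .
\]
Hence $Q_1\cdots Q_m\ne0$. Expanding this product gives irreps $\chi_j$, all of
whose nodes have $a_v>\alpha$, with $P_{\chi_1}\cdots P_{\chi_L}\ne0$.
In particular $P_{\chi_{j-1}}P_{\chi_j}\ne0$, so $\chi_{j-1}$ occurs in
$\chi_j|_{K_{j-1}}$. We take $\chi_0$ to be trivial.
\end{proof}

\subsection{A multiscale test for the normalized energy}

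Call $Z$ \emph{flat} if every nonzero value of $Z$ has modulus in $(1/2,1]$.
The test below uses the trade-off between anchors and offsets introduced in
\cite{CL26}.

\begin{lemma}[Node test]\label{lem:test}
Let $Z$ be flat, $0<\alpha,\gamma\le1$, and $J=1+\ceil{\log(2/\alpha)}$.
Fix a stage and at most $M$ of its nodes, each of dimension at most $M$.
There is a test that, with probability at least $1-\gamma$, accepts all these
nodes with $a_v>\alpha$ and rejects all those with $a_v\le\alpha/(320J)$.
It uses $O(J^2h^2/\alpha)$ queries, where $h=O(\log(2M/(\alpha\gamma)))$.
The queries do not depend on $Z$ or on the nodes.
\end{lemma}

\begin{proof}
For each resolution $w\in\{1,2,4,\dots,2^{J-1}\}$, put $p_w=\alpha w/(4J)\le1$.
Draw $n_w=\ceil{8h/p_w}$ uniform anchors, and $10^4hw$ independent offsets for
each anchor, where $h$ is an integer fixed below. This uses $O(J^2h^2/\alpha)$
queries $tz$.

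At an anchor $t$, let $\wt B$ and $\wt\nu$ be the empirical versions of
$B=B_v(t)$ and $\nu=\nu(t)$. Call $t$ a \emph{witness} for $v$ if $\wt\nu>0$
and $\norm{\wt B}^2\ge\wt\nu/(4w)$. Accept $v$ if some resolution has at least
$4h$ witnesses.

\emph{One anchor.}
By Proposition~\ref{prop:bernstein}, except with probability
$(2M+2)\exp(-h)$, both $\norm{\wt B-B}$ and $|\wt\nu-\nu|$ are at most
\[
 \omega=0.02\sqrt{\nu/w}+0.0002/w .
\]
We claim that on this event
\begin{equation}\label{eq:witness}
 x_v(t)\ge\frac1w\ \Longrightarrow\ t\text{ is a witness}\
 \Longrightarrow\ x_v(t)\ge\frac1{8w}.
\end{equation}
Flatness gives $|Z|\le2|Z|^2$, so $\norm B\le2\nu$ and $\norm{\wt B}\le2\wt\nu$.
Thus $x_v(t)\le4\nu$, and every witness has $\wt\nu\ge1/(16w)$.

If $\nu<1/(25w)$, then $x_v(t)<1/w$ and $\wt\nu\le\nu+\omega<1/(16w)$. Both
implications are then vacuous. Otherwise
$\omega\le\frac1{40}\sqrt{\nu/w}\le\nu/8$. In that case $x_v(t)\ge1/w$ gives
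$\norm{\wt B}^2\ge(39/40)^2\nu/w\ge\wt\nu/(4w)$. A witness has
$\norm B\ge(\sqrt{7/32}-1/40)\sqrt{\nu/w}\ge\sqrt{\nu/(8w)}$.
This proves \eqref{eq:witness}.

\emph{Completeness.}
Every $x\in[0,1]$ satisfies
$x\le\alpha/2+\sum_w(2/w)\mathbf 1[x\ge1/w]$. If $a_v>\alpha$, some resolution
therefore has $\Pr_t[x_v(t)\ge1/w]\ge p_w$. At least $8h$ such anchors are
expected there. At least $4h$ occur, except with probability $\exp(-h)$.

\emph{Soundness.}
If $a_v\le\alpha/(320J)$, Markov's inequality gives
$\Pr_t[x_v(t)\ge1/(8w)]\le p_w/10$ for every $w$. The expected number of such
anchors at resolution $w$ is at most $0.9h$. It reaches $4h$ with probability
at most $(0.9\,\mathrm e/4)^{4h}\le\exp(-h)$.

There are $O(hJ/\alpha)$ anchors in all. The total failure probability is
therefore $O(M^2hJ\exp(-h)/\alpha)$, which is at most $\gamma$ for a suitable
$h=O(\log(2M/(\alpha\gamma)))$.
\end{proof}

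\subsection{The locator}

\begin{proposition}\label{prop:locate}
Let $Z$ be flat and $0<\theta,\gamma\le1/2$. Put
$\alpha=\theta^2/(3\mathcal L)$, let $J$ be as in Lemma~\ref{lem:test}, and
put $\Xi=\log(b\log N/(\theta\gamma))$. With probability at least $1-\gamma$,
one can list inequivalent irreps of total dimension at most $320J/\alpha$,
including every $\rho$ with $\norm{\wh Z(\rho)}>\theta\norm Z_2$. The algorithm
uses $O(\theta^{-2}\mathcal L\,\Xi^4\log N)$ nonadaptive queries and
$\poly(b,1/\theta,\log N,\log(1/\gamma))$ operations.
\end{proposition}

\begin{proof}
We build a list $\Lambda_j$ of irreps of $K_j$, starting with the trivial irrep
of $K_0$. Each stage applies Lemma~\ref{lem:test} on independent samples, with
$M=\ceil{640b'J/\alpha}$ and failure probability $\gamma/(2\log N)$.

\emph{Short steps.}
For each $\psi\in\Lambda_{j-1}$, form the representation induced to $K_j$.
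Its matrix at $x$ has the block $\psi(y)$ in position $(u',u)$, where $u,u'$
are transversal elements and $xu=u'y$. Decompose it by Lemma~\ref{lem:split}.
By Frobenius reciprocity, its constituents are exactly the irreps of $K_j$
whose restriction contains $\psi$. Remove duplicates, test these nodes, and let
$\Lambda_j$ consist of the accepted ones.

\emph{Long steps.}
For each $\psi\in\Lambda_{j-1}$, solve $U\psi(y)=\psi(gyg^{-1})U$ as $y$ runs
over the generators of $K_{j-1}$. If only $U=0$ solves these equations, then
$\psi$ has no extension and we discard it. Otherwise scale $U$ to be unitary
and to have an eigenvalue equal to one. By Schur's lemma,
$\psi(g^p)=\zeta U^p$ for a scalar $\zeta$. This scalar is an eigenvalue of
$\psi(g^p)$, hence a root of unity of order at most $N$. Lemma~\ref{lem:phase}
finds a rational $\varphi_0$ with $\zeta=e(\varphi_0)$. Setting
$\wt\psi(g)=e(\varphi_0/p)U$ defines an extension, since both the conjugation
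relation and $\wt\psi(g)^p=\psi(g^p)$ hold.

At the first stage, test $(\psi,A)$ for both halves $A$ of $[0,1)$. At each
later stage, test the two halves of every accepted interval. A final interval
contains at most one multiple $\varphi$ of $1/p$. Let $\Lambda_j$ consist of
the irreps $\wt\psi_\varphi$ obtained from accepted final nodes.

\emph{Correctness.}
The nodes tested at a stage depend only on earlier samples. So
Lemma~\ref{lem:test} applies conditionally, as long as their number and
dimensions are at most $M$. If a stage succeeds, item~1 of
Lemma~\ref{lem:energy} bounds the total dimension of its accepted nodes by
$320J/\alpha$. The nodes of the next stage then obey the bound $M$. Hence all
stages succeed with probability at least $1-\gamma$.

On this event, induction on $j$ shows that each $\chi_j$ from item~2 of
Lemma~\ref{lem:energy} lies in $\Lambda_j$. That lemma holds for every choice
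of the extensions $\wt\psi$, so it holds for the algorithm's choice.
In particular, $\rho\in\Lambda_L$. Finally, $J$ and $h$ are $O(\Xi)$, and there
are at most $2\log N$ stages. This gives the stated costs.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:chain}}

We first remove the flatness assumption and estimate the coefficients.

\begin{proposition}\label{prop:linf}
Let $R$ be any signal and $0<\tau,\gamma\le1/2$. One can compute an explicit
signal $E$ with $\norm{\wh E-\wh R}_\infty\le\tau\norm R_2$, with probability
at least $1-\gamma$. The algorithm uses
$O\bigl(\tau^{-2}\mathcal L\log N\log^5(b\log N/(\tau\gamma))\bigr)$
nonadaptive queries and $\poly(b,1/\tau,\log N,\log(1/\gamma))$ operations.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:clip} with failure probability $\gamma/3$, and condition
on its success. If $\lambda=0$, return $E=0$. Otherwise put
$m=\ceil{\log(64/\tau^2)}$ and
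\[
 R_i=R\cdot\mathbf 1[\,2^{-i-1}\lambda<|R|\le2^{-i}\lambda\,],\qquad 0\le i<m .
\]
Then $\norm{R-\sum_iR_i}_1\le\tau\norm R_2/4+2^{-m}\lambda\le\tau\norm R_2/2$.
Since the supports are disjoint, $\sum_i\norm{R_i}_2\le\sqrt m\,\norm R_2$.

Each signal $2^iR_i/\lambda$ is flat. Apply Proposition~\ref{prop:locate} to
each of them, with $\theta=\tau/(2\sqrt m)$ and failure probability
$\gamma/(3m)$. One set of queries serves all $m$ runs. Let $\Lambda$ be the
union of the lists, without duplicates. For $\rho\notin\Lambda$,
\[
 \norm{\wh R(\rho)}\le\frac\tau2\norm R_2+\theta\sum_i\norm{R_i}_2
 \le\tau\norm R_2 ,
\]
and we set $\wh E(\rho)=0$.

For $\rho\in\Lambda$, let $\wh E(\rho)$ be the mean of $R'(g)\rho(g)^*$ over
$\ceil{100h/\tau^2}$ new uniform points. We apply
Proposition~\ref{prop:bernstein} with a union bound over $\Lambda$. Taking
$h=O(\log(\log N/(\tau\gamma)))$, all these means are within
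$0.52\,\tau\norm R_2$ of $\wh{R'}(\rho)$, except with probability $\gamma/3$.
Clipping adds at most $\tau\norm R_2/4$ to the error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Set $\tau=\eps/(24\sqrt k)$, $n=\ceil{\log(1/\delta)}$, and $Y_0=0$.
For $0\le i<n$, apply Proposition~\ref{prop:linf} to $X-Y_i$ on independent
samples, with $\gamma=1/(10n)$. Call the result $E_i$, and put
$Y_{i+1}=\HT_k(Y_i+E_i)$. Equivalent irreps are identified by
Lemma~\ref{lem:split}. The output is $Y_n$.

All calls succeed with probability at least $9/10$. Lemma~\ref{lem:ht} then
gives, with $\sigma=\sigma_k(X)$,
\[
 \norm{X-Y_{i+1}}_2\le\sigma+\frac\eps8\norm{X-Y_i}_2 ,
 \qquad\text{so}\qquad
 \norm{X-Y_n}_2\le\Bigl(1+\frac\eps7\Bigr)\sigma
 +\Bigl(\frac\eps8\Bigr)^n\norm X_2 .
\]
Now use $(x+y)^2\le(1+\eps/2)x^2+(1+2/\eps)y^2$. The error bound follows from
$(1+\eps/2)(1+\eps/7)^2\le1+\eps$ and $(1+2/\eps)(\eps/8)^{2n}\le\delta$.

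No query location depends on an answer. The costs are $n$ times those of
Proposition~\ref{prop:linf}, with a polynomial overhead in time for evaluating
and thresholding the explicit signals.
\end{proof}

\section{Low-rank approximation of group matrices}\label{sec:matrices}

The \emph{group matrix} of $X$ is $A_X=(X(gh))_{g,h\in G}$. Up to a permutation
of the rows, such matrices include circulants and the adjacency matrices of all
Cayley graphs. Theorem~\ref{thm:main} lets us compete with low-rank matrices
that have no group structure at all.

\begin{corollary}
Let $G$ be a black-box group, $1\le k\le|G|$, and $0<\eps\le1$.
In $\poly(k,1/\eps,\ell,\log N)$ nonadaptive queries and operations, one can
compute an explicit $Y$ with $\rank A_Y\le k+\ceil{k/\eps}$ such that, with
probability at least $9/10$,
\[
 \norm{A_X-A_Y}_F^2\le(1+3\eps)\min_{\rank B\le k}\norm{A_X-B}_F^2 .
\]
\end{corollary}

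\begin{proof}
As operators, $A_XA_X^*/|G|^2=S_X$. By Lemma~\ref{lem:cov}, the singular values
of $A_X/|G|$ come in blocks of $d_\rho$ equal values, one block for each
singular value of each $\wh X(\rho)$. In particular, $\rank A_Y=\spar(Y)$.

Sort the blocks in decreasing order. Let $\mu$ be the sum of the squared
singular values after position $k$, so that the minimum above is $|G|^2\mu$.
Put $k'=k+\ceil{k/\eps}$. If the block containing position $k$ ends by position
$k'$, then $\sigma_{k'}(X)^2\le\mu$. Otherwise let $s$ be its value. Then
$\mu\ge(k/\eps)s^2$, and keeping only the earlier blocks gives
$\sigma_{k'}(X)^2\le\mu+ks^2\le(1+\eps)\mu$. Apply Theorem~\ref{thm:main} with
sparsity $k'$, and use $\norm{A_X-A_Y}_F=|G|\,\norm{X-Y}_2$.
\end{proof}

\end{document}
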